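# Learning $k$-Term DNF with Queries beyond the Cube-Root Exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

We apply a loose analogue of the normalized influences of Iyer, Tal and Whitmeyer [CCC, 2021] from junta testing to the distribution-free learning of DNF formulas. We prove the following for PAC learning with membership queries.

1. For every constant $\delta>0$, DNF formulas with $k$ terms over $n$ variables can be learned to error $\varepsilon$ in time $\mathrm{poly}(n,1/\varepsilon)\cdot 2^{O(k^{2/7+\delta})}$.
2. Consequently, formulas with $(\log n)^c$ terms can be learned in polynomial time for every $c<7/2$.

The best previous bound of this form was $\mathrm{poly}(n,1/\varepsilon)\cdot 2^{\tilde O(\sqrt k)}$, due to Alman, Nadimpalli, Patel and Servedio [FOCS, 2025]. Our exponent is also below the exponent $1/3$ in the $2^{\tilde O(n^{1/3})}$ algorithm of Klivans and Servedio. The proof uses a normalized influence that is defined for any distribution on negative examples and has total at most $k$.

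## 1 Introduction

A DNF formula is an OR of terms, each of which is an AND of literals. Learning such formulas has been a central problem since Valiant [Val84] introduced the PAC model.

We work in the PAC model with membership queries. The target $f:\{0,1\}^n\to\{0,1\}$ is a DNF with at most $k$ terms, of any length. The learner receives labelled examples from an unknown distribution $\mathcal D$ and may evaluate $f$ at points of its choice. With probability $2/3$ it must output a circuit that disagrees with $f$ on at most an $\varepsilon$ fraction of $\mathcal D$. The resource of interest is running time.

### 1.1 Learning DNF with Few Terms

Valiant's algorithm takes time $n^{O(k)}$ and makes no queries. Blum and Rudich [BR95] used queries to reach time $\mathrm{poly}(n)2^{O(k)}$, and several other methods later matched this bound [Bsh95, Kus97, BBB+00]. Improving the dependence on $k$ is a long-standing problem. The first progress came from Alman, Nadimpalli, Patel and Servedio [ANPS25], who obtained $\mathrm{poly}(n)2^{\tilde O(\sqrt k)}$. These algorithms work with equivalence queries, and hence also in our model.

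For large $k$, the benchmark is the $2^{O(n^{1/3}\log k\log n)}$ algorithm of Klivans and Servedio [KS04]. The exponent $1/3$ also governs the agnostic conjunction learners of Chen, Patel and Servedio [CPS26] and of Diakonikolas, Kane and Ren [DKR25]. Queries cannot be expected to remove the difficulty altogether: under cryptographic assumptions, they do not help to learn general DNF in polynomial time [AK95].

This leaves two questions. Can the exponent $1/2$ of [ANPS25] be lowered? Can it be lowered below $1/3$, which would improve on [KS04] already for $k=n$?

### 1.2 Our Results

We answer both questions affirmatively.

**Theorem 1.1.** *For every constant $\delta>0$, the class of $k$-term DNF formulas is PAC learnable with membership queries, under arbitrary distributions, in time $\mathrm{poly}(n,1/\varepsilon)\cdot2^{O(k^{2/7+\delta})}$.*

The running time is polynomial for $k=(\log n)^c$ with $c<7/2$, whereas [ANPS25] gives $c<2$. It improves on [KS04] whenever $k\le n^{c}$ with $c<7/6$. Unlike those two results, ours is proved in the PAC model only, and not in the exact model.

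One ingredient of the proof makes no queries.

**Theorem 1.2 (Informal).** *Given a distribution $\nu$ and a set $E$ of $m$ variables, one can construct $2^{\tilde O(m^{1/4+\delta})}$ Boolean features with the following property. Every conjunction with at most $\sqrt m$ variables outside $E$ is approximated from below by a linear combination of the features that retains half of its $\nu$-mass.*

### 1.3 Structure of this Paper

Section 2 fixes notation, and Section 3 outlines the proofs and the origin of their ideas. Section 4 proves Theorem 1.2. Section 5 reduces the number of variables to $\mathrm{poly}(k)$. Section 6 introduces normalized influences and proves Theorem 1.1.

## 2 Preliminaries

Fix $\delta\in(0,1)$. We assume that $k$ and $m$ exceed a constant depending on $\delta$. The notation $\tilde O$ hides factors polylogarithmic in $k$, or in $m$ in Section 4. Thus $2^{\tilde O(1)}$ means quasi-polynomial. For a finite measure $\mu$ we write $\mu(\phi)=\sum_x\mu(x)\phi(x)$.

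### 2.1 Terms and Sensitive Variables

We identify a conjunction $C$ with its set of literals and with its indicator function. Its variables are $\mathrm{var}(C)$. A point is *adjacent to $C$ at $a$* if $a$ is the only literal of $C$ that it violates.

For a DNF $g$, let $\mathrm{Sens}(x)$ be the set of variables whose flip changes $g(x)$. If $g(z)=0$, a literal $a$ is *pivotal* at $z$ when $z$ violates $a$ and the variable of $a$ is sensitive. The following is immediate.

**Fact 2.1.** *If $x$ satisfies a term $C$ of $g$, then $\mathrm{Sens}(x)\subseteq\mathrm{var}(C)$. If $g(z)=0$, then $a$ is pivotal at $z$ exactly when $z$ is adjacent at $a$ to some term.*

### 2.2 Polynomials

The *weight* of a polynomial or linear combination is the sum of the absolute values of its coefficients. Weight is submultiplicative.

**Fact 2.2 ([Pat92], with standard error reduction).** *For integers $0\le\lambda\le M$ and $\xi\in(0,1/2)$, some univariate polynomial of degree $d=O(\sqrt{M(\lambda+1)}\log(1/\xi))$ maps $\{0,\dots,M\}$ into $[0,1]$ and is within $\xi$ of $\mathbf 1[a\le\lambda]$ on that set.*

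We may take $d\le M$. Newton's formula then writes the polynomial as $\sum_{i\le d}c_i\binom ai$ with $|c_i|\le2^i$. Substituting a sum of $M'$ bits therefore gives a multilinear polynomial of weight at most $(2M'+1)^d$. When $M'=M$, this polynomial is bounded on the cube, so perturbing each input bit by at most $\xi'\le1/M$ changes its value by $O(M\xi')$.

### 2.3 Probability and Boosting

We use Pinsker's inequality and the following form of the Marcinkiewicz–Zygmund inequality.

**Fact 2.3.** *If $Y_1,\dots,Y_s$ are i.i.d. with mean zero and $a\ge2$, then $\|\frac1s\sum_iY_i\|_a\le2\sqrt{a/s}\,\|Y_1\|_a$.*

For a distribution $\mu$ on points labelled by $f$, let $\mu_+$ and $\mu_-$ be its unnormalized restrictions to $f^{-1}(1)$ and $f^{-1}(0)$. The *advantage* of a Boolean function $\phi$ is $|\mu_+(\phi)-\mu_-(\phi)|$. Boosting [Fre95] and Occam's razor [BEHW87] give the next fact.

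**Fact 2.4.** *Suppose that an algorithm, given queries to $f$ and an explicit distribution $\mu$ on $M$ labelled points, runs in time $\mathrm{poly}(n,M)2^{O(D)}$. Suppose that with probability $\Omega(1/n)$ it outputs a circuit with advantage $2^{-O(D)}$ and size $\mathrm{poly}(n)2^{O(D)}$, independent of $M$. Then $f$ is PAC learnable with queries in time $\mathrm{poly}(n,1/\varepsilon)2^{O(D)}$.*

## 3 Overview of Techniques

### 3.1 Techniques for Theorem 1.2

View an example as the set $X$ of literals that it violates, and a conjunction as a set $S$ of literals. We must test whether $X\cap S=\emptyset$.

We first divide the examples into cells in which conditioning on a few elements barely changes the marginals. If a noticeable fraction of a cell avoids $S$, the elements of $S$ must be correlated. These correlations let us cover $S$ by *containers*, taken from a quasi-polynomial family that does not depend on $S$.

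One part of $S$ is covered by about $\sqrt m$ containers, which a typical satisfying example meets in about $\sqrt m$ places. A polynomial of degree about $m^{1/4}$ tests this part. The rest of $S$ lies in a set that has a short description and contains half of an average example. We recurse on that set.

### 3.2 Techniques for Theorem 1.1

Iyer, Tal and Whitmeyer [ITW21] shrink the candidate variables of a $k$-junta from about $k^2$ to $O(k)$. They normalize influences, following Talagrand [Tal94], so that the total is bounded while the target variables keep a large share. They then branch over sampled variables and finish by low-degree estimation. We borrow the aim of shrinking the candidates by a score with bounded total; our score is defined from pivotal literals.

After preprocessing there are about $k^2$ candidate variables. We want to confine almost all of some term to about $k^{8/7}$ of them, because $(k^{8/7})^{1/4}=k^{2/7}$.

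Flipping bits of a positive example reveals a literal of a term unless the flip satisfies another term, which *shields* that literal. Shields are invisible at positive examples, but at negative examples they appear as pivotal literals. If our features cannot yet distinguish the labels, then the shields coming from terms that we have already confined also occur at negative examples. Normalized influences locate the shielded variables. We freeze them and run a random walk, which confines a new term. This can happen at most $k$ times, so eventually a feature distinguishes the labels.

### 3.3 Sources of the Ideas

Besides [ITW21], we use the following earlier ideas.

- Protected variables and the shortening of terms by bit flips come from [BR95, ANPS25]. The use of noise to isolate variables of short terms comes from [ANPS25].
- Removing candidate literals with sampled examples before applying a Chebyshev polynomial comes from [CPS26, DKR25], and is related to the disjointness protocol of [BFS86]. The exponent $1/4$ also appears in work on quantum disjointness under product distributions [BGK15].
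- Lemma 4.3 is a form of correlation rounding [BRS11]. Lemma 4.4 draws on hypergraph containers [BMS15] and on the use of high moments in [KM23].
- Lemma 4.5 is a polynomial analogue of variable-time search [Amb10]. The counting in Lemma 5.2 resembles Tarsi's lemma [AL86].

## 4 Approximating Conjunctions with Few Features

**Theorem 4.1 (Formal version of Theorem 1.2).** *Let $m\le N\le m^{O(1)}$ and let $\gamma=2^{-\tilde O(1)}\le1/2$. Given an explicit distribution $\nu$ on $\{0,1\}^N$ and a set $E$ of at most $m/2$ variables, a randomized algorithm runs in time $\mathrm{poly}(|\mathrm{supp}\,\nu|)2^{O(D)}$, where $D=\tilde O(m^{1/4+\delta})$. It outputs at most $2^D$ Boolean circuits, each of size at most $2^D$.*

*With probability at least $1/2$, for every conjunction $Q$ with at most $\sqrt m$ variables outside $E$, some linear combination $F$ of these circuits has weight at most $2^D$ and satisfies*
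$$F\le Q+\gamma\ \text{ everywhere},\qquad \nu(F)\ge\tfrac12\nu(Q)-\gamma .$$

Let $\mathcal U$ be the set of literals on $E$, and let $X=X(x)\subseteq\mathcal U$ consist of those that $x$ violates. Put
$$h=\lceil m^{1/4}\rceil,\quad R=\lceil\log_2(8m/\gamma)\rceil,\quad\gamma'=\frac{\gamma}{8R},\quad\Delta=m^\delta\log_2m,\quad K=4(1+\ln4m).$$
A further parameter $\ell=\tilde O(1)$ is fixed in Section 4.4.

### 4.1 Stable Distributions

Let $\nu$ be a distribution on $r$-element subsets of $\mathcal U$. Let $p_X$ be the uniform distribution on $X$, and put $q=\mathbf E\,p_X$. For a tuple $\tau$ of elements with $\nu(\tau\subseteq X)>0$, put $q_\tau=\mathbf E[p_X\mid\tau\subseteq X]$.

**Definition 4.2.** The distribution $\nu$ is *stable* if:

- (S1) $\mathrm{KL}(q_\tau\|q)\le1/h$ for all such $\tau$ of length at most $\ell$;
- (S2) each probability $\nu(j\in X)$ is either $0$ or at least $\gamma'/m^2$.

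**Lemma 4.3.** *One can partition the $r$-element sets into $2^{\tilde O(h)}$ cells, each recognized by a circuit of size $2^{\tilde O(h)}$. Apart from discarded cells of total mass at most $2\gamma'$, the conditional distribution on each cell is stable.*

*Proof.* Put $d_0=\lceil2h\ln m\rceil\lceil\log_2(1/\gamma')\rceil$ and run the following procedure from depth $0$.

> **Algorithm 1: Splitting a cell at depth $d$.**
> 1. If $d=d_0$, discard the cell.
> 2. While the cell has positive mass and is not stable, do one of the following.
>    - If (S2) fails at $j$, remove and discard the sets containing $j$.
>    - If (S1) fails at $\tau$, remove the sets containing $\tau$ and split them at depth $d+1$.
> 3. Output what remains, or discard it if its mass is zero.

A call uses each element and tuple at most once. This bounds the number of cells and the size of their circuits.

Give a cell the potential $(\text{mass})\cdot H(q)$, where $H$ is entropy. Dividing it into parts with masses $m_1,m_2$ and marginals $q_1,q_2$ lowers the total potential by $m_1\mathrm{KL}(q_1\|q)+m_2\mathrm{KL}(q_2\|q)$. So each recursive call lowers the potential by at least its mass divided by $h$.

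The descendants of a call therefore have total mass at most $h\ln m$ times its own. Mass does not increase with depth, so it halves every $\lceil2h\ln m\rceil$ levels. At most $\gamma'$ reaches depth $d_0$. The (S2) steps discard at most $\gamma'/m$ per level, and $d_0\le m$. ∎

**Lemma 4.4 (Containers).** *Let $\nu$ be stable with $r>h^2$, and let $V=\{j:q(j)\ge1/(4m)\}$. One can compute $2^{\tilde O(1)}$ subsets of $V$, called containers, with the following property. For every nonempty $S\subseteq V$ with $\nu(X\cap S=\emptyset)\ge\gamma'$, some container $\Gamma$, with $\kappa=q(\Gamma\cap S)/q(S)$, satisfies one of:*

- *(I) $\kappa\ge1/(4h^2\Delta)$ and $|\Gamma|\le24\kappa\Delta h^3$;*
- *(II) $\kappa\ge1/h$ and $q(\Gamma)\le\kappa/K$.*

The proof is deferred to Section 4.4.

### 4.2 Searching a List of Containers

**Lemma 4.5.** *Let $S,\Gamma_1,\dots,\Gamma_M\subseteq\mathcal U$, let $M\le G\le m^2$, and let $\xi=2^{-\tilde O(1)}$. Write $c_i=|X\cap\Gamma_i|$, and let $\nu'$ be a distribution on sets disjoint from $S$. There is a Boolean function $F^*$ such that:*

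1. *$F^*(X)=0$ whenever $X$ meets $S\cap\bigcup_i\Gamma_i$;*
2. *$\nu'(F^*=0)\le\nu'(\sum_ic_i>G)+\xi$;*
3. *$F^*$ is everywhere within $\xi$ of a polynomial of degree $\tilde O(\sqrt G)$ and weight $2^{\tilde O(\sqrt G)}$ in the bits $\mathbf 1[j\in X]$ and $\mathbf 1[c_i\ge v]$.*

*Proof.* For each power of two $v\le G$, call an index $i$ *$v$-loaded* if $v\le c_i<2v$. Assign the indices independently and uniformly to $J_v=\lceil G/v\rceil$ groups.

If $\sum c_i\le G$, at most $J_v$ indices are $v$-loaded. By Chernoff bounds and averaging, we can fix the assignments so that the following holds for some $\lambda=\tilde O(1)$. Every group has size at most $2M/J_v+\lambda$. Moreover, apart from $\nu'$-mass $\xi$, the condition $\sum c_i\le G$ implies that no group for any $v$ has more than $\lambda$ indices that are $v$-loaded.

A group *passes* if it has at most $\lambda$ $v$-loaded indices and none of them has $X\cap\Gamma_i\cap S\ne\emptyset$. Set $F^*=1$ if no $c_i$ exceeds $G$ and all groups pass. Items 1 and 2 follow.

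For item 3, fix $v$ and a sufficiently small $\xi'=2^{-\tilde O(1)}$. Apply Fact 2.2 with range $2v$ to $|X\cap\Gamma_i\cap S|$, and multiply by the indicator that $i$ is $v$-loaded. This gives a polynomial $I_i\in[0,1]$ of degree $\tilde O(\sqrt v)$. It vanishes unless $i$ is $v$-loaded, and in that case is within $\xi'$ of $\mathbf 1[X\cap\Gamma_i\cap S\neq\emptyset]$.

For one group, consider
$$\sum_{A:\,|A|\le\lambda}(-1)^{|A|}\prod_{i\in A}I_i ,$$
where $A$ ranges over subsets of the group. This equals $\prod_i(1-I_i)$ if at most $\lambda$ indices are $v$-loaded. Its absolute value is always at most $(M+1)^\lambda$. Multiply it by an approximation, with error $\xi'(M+1)^{-\lambda}$, to the indicator that at most $\lambda$ indices are $v$-loaded. The product approximates "the group passes" within $O(\lambda\xi')$, and has degree $\tilde O(\sqrt v+\sqrt{M/J_v})$.

Substitute these products into an approximation of AND on $J_v$ bits. The degree becomes $\tilde O(\sqrt{J_vv}+\sqrt M)=\tilde O(\sqrt G)$. Finally, multiply over all $v$, and by an approximation to the AND of the bits $\mathbf 1[c_i\le G]$. The error and weight bounds follow from Section 2.2. ∎

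### 4.3 Proof of Theorem 4.1

**The tree.** A node consists of a region of $\{0,1\}^N$ and a set $U\subseteq\mathcal U$. The root has the whole cube and $U=\mathcal U$. At each node, the points with $|X\cap U|\le h^2$ form the *terminal* cell.

At depth $R$ all other points are discarded. At smaller depths we group them by $|X\cap U|$ and discard groups of mass zero. We split each remaining group by Lemma 4.3, applied to the conditional distribution of $X\cap U$.

A stable cell has one child for each list of at most $hK/4$ of its containers. The region of the child is the cell. Its set $U'$ is the union of $U\setminus V$ and the listed containers. The tree has $2^{\tilde O(h)}$ nodes.

**Sampled examples.** In each stable cell, draw $\lceil2h\ln m\rceil+1$ independent batches of $\lceil8hN/\gamma'\rceil$ examples. Call a set $O$ *available* if it is the union of the sets $X$ of at most one example per batch.

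With probability at least $1/2$, the following holds for every stable cell and every conjunction $Q$ with $\nu(Q\mid\text{cell})\ge\gamma'$:

> (∗) Some available $O$, formed from examples satisfying $Q$, contains every $j$ with $\nu(j\in X\mid Q,\text{cell})\ge1/h$.

Indeed, with probability at least $\gamma'/(2h)$, a fresh example satisfies $Q$ and contains a $1/(2h)$ fraction of the elements still missing. A batch lacks such an example with probability at most $e^{-4N}$. Take a union bound over the batches, the cells and the $3^N$ conjunctions.

**The circuits.** Choose a terminal cell, and one available $O$ for each stable cell on the path to it. Take the indicator of the terminal cell times a monomial of degree $\tilde O(h\sqrt\Delta)$ in two kinds of bits: the literals of $x$, and the bits $\mathbf 1[|X\cap(\Gamma\setminus O)|\ge v]$. Here $\Gamma$ is a container of a cell on the path and $O$ is the set chosen for that cell. There are $2^{\tilde O(m^{1/4+\delta})}$ such products, and each has a circuit of that size.

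**Approximating $Q$.** Assume (∗) and let $S=Q\cap\mathcal U$. Descend from the root, abandoning each stable cell with $\nu(Q\mid\text{cell})<\gamma'$.

In any other stable cell, cover $S\cap V$ by repeatedly applying Lemma 4.4 to its uncovered part. Before the last step, the uncovered $q$-mass is at least $1/(4m)$. Hence the fractions $\kappa$ sum to at most $1+\ln4m=K/4$. It follows that:

- There are at most $hK/4$ containers of type (II), of total $q$-mass at most $1/4$.
- There are at most $h^2\Delta K$ containers of type (I), of total size at most $6K\Delta h^3$.

Continue to the child given by the type (II) containers. Since $q(U\setminus V)\le1/4$, we have $q(U')\le1/2$. The type (I) containers cover $S\cap(U\setminus U')$.

Remove the set $O$ of (∗) from each type (I) container. They still cover $S\cap(U\setminus U')$, because $O\cap S=\emptyset$. Conditioned on $Q$ and the cell, the expected value of $\sum c_i$ is now at most $6K\Delta h^2$. Apply Lemma 4.5 with $G=\lceil24RK\Delta h^2\rceil$ and $\xi=\gamma/(100R)$. By Markov's inequality, the resulting test rejects at most a $1/(2R)$ fraction of the mass of $Q$ in the cell.

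In a terminal cell, test $X\cap U\cap S=\emptyset$ by Fact 2.2 with range $h^2$. Test the at most $\sqrt m$ literals outside $E$ in the same way. Use error $\xi$ for both.

Let $F$ be the sum, over the terminal cells reached, of the cell's indicator times all the polynomials on its path. It is a combination of our circuits with the stated weight. Each point lies in at most one of these cells. So $F$ is within $\gamma/2$ of the Boolean function $F^*$ obtained by performing the tests exactly, and $F^*\le Q$.

It remains to bound the mass of $Q$ that $F^*$ loses.

- Discarded and abandoned cells at depths below $R$ account for at most $3R\gamma'=3\gamma/8$.
- The expectation of $|X\cap U|$, counting finished points as zero, halves at each level. So at most $m2^{-R}\le\gamma/8$ is discarded at depth $R$.
- The tests of Lemma 4.5 reject at most $\nu(Q)/2$ in total.

Hence $\nu(F^*)\ge\nu(Q)/2-\gamma/2$. ∎

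### 4.4 Proof of Lemma 4.4

Put $\alpha=\delta/(\delta+3/4)$, $c=512^{-1/\alpha}$ and $\theta=(c/8K)^4$. Let $t$ and $a$ be the least even integers with $2^{-t}\le\gamma'$ and $2^{a-1}\ge m^2/\gamma'$. Set $s=\lceil64a/\theta^2\rceil$ and $\ell=ts$.

On the support of $q$, define $\rho_X=p_X/q$ and
$$\Lambda(\tau)=\mathbf E_X\prod_i\rho_X(\tau_i),\qquad\chi(\tau)=\Big|\mathbf E_X\prod_{i=1}^t(\rho_X(\tau_i)-1)\Big|,$$
where $\chi$ takes $t$-tuples. All sets have the same size, so $\Lambda(\tau j)=\Lambda(\tau)\,q_\tau(j)/q(j)$ whenever $\Lambda(\tau)>0$. Also $\mathbf E_q\rho_X=1$.

**Claim 4.6.** $\mathbf E_{\tau\sim q^t}\chi(\tau)\le\theta^t$.

*Proof.* Let $u(\tau)$ be the sign of the expression inside the absolute value. Put $\bar u=\prod_i(\mathrm{Id}-\mathbf E_i)u$, where $\mathbf E_i$ averages coordinate $i$ under $q$. Then $|\bar u|\le2^t$, the function $\bar u$ has mean zero in each coordinate, and $\mathbf E\chi=\mathbf E_{q^t}[\bar u\Lambda]$.

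Arrange $\omega\sim q^\ell$ in $t$ rows of length $s$. Let $W(\omega)$ be the average of $\bar u$ over all choices of one entry per row. Integrating out the unused entries gives $\mathbf E\chi=\mathbf E[W(\omega)\Lambda(\omega)]$. Applying Fact 2.3 one row at a time gives $\|W\|_a\le(4\sqrt{a/s})^t\le(\theta/2)^t$.

Let $a'=a/(a-1)$. By (S2), each ratio $y=q_\tau(j)/q(j)$ is at most $2^{a-1}$, and therefore $y^{a'}\le y+2(y-1)^+$. By (S1) and Pinsker's inequality, $\mathbf E_q\,y^{a'}\le1+2h^{-1/2}$. Hence $\|\Lambda\|_{a'}\le(1+2h^{-1/2})^\ell\le2$. Hölder's inequality finishes the proof. ∎

For $|\tau|\le t$, let $d(\tau)$ be the average of $\chi$ over completions of $\tau$ drawn from $q$. The containers are the following sets, for $|\tau|<t$ and $L$ a power of two:
$$\Gamma^{\rm I}_{\tau,L}=\{j\in V:q_\tau(j)\ge Lq(j)\}\qquad(2\le L\le4h^2),$$
$$\Gamma^{\rm II}_{\tau,L}=\{j\in V:d(\tau j)\ge Ld(\tau)\}\qquad(1\le L\le h).$$
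The first kind is defined when $\Lambda(\tau)>0$, and the second when $d(\tau)>0$. Let $q^S$ be $q$ conditioned on $S$.

**Containers of type (I).** We have $y\ln y-y+1\ge y/6$ for $y\ge2$. So (S1) gives $q(\Gamma^{\rm I}_{\tau,L})\le6/(hL)$, and thus $|\Gamma^{\rm I}_{\tau,L}|\le24h^3/L$. If some $q^S(\Gamma^{\rm I}_{\tau,L})$ is at least $1/(L\Delta)$, then (I) holds. Assume that none is.

On $V$ we have $q_\tau/q\le4m/r\le4h^2\le m$. Summing over levels gives
$$\mathbf E_{q^S}(q_\tau/q)^{1+\delta}\le4+\sum_L\frac{(2L)^{1+\delta}}{L\Delta}\le8 .$$
Now draw $\tau\sim(q^S)^t$. For each set $I$ of positions, $\mathbf E\,\Lambda(\tau_I)^{1+\delta}\le8^{|I|}$. Since $\chi(\tau)\le\sum_I\Lambda(\tau_I)$, we get $\|\chi\|_{1+\delta}\le16^t$. On the other hand, $t$ is even, so
$$\mathbf E\chi\ \ge\ \mathbf E_X\Big(\frac{p_X(S)}{q(S)}-1\Big)^t\ \ge\ \nu(X\cap S=\emptyset)\ \ge\ 2^{-t}.$$
Hölder's inequality gives $\mathbf E\chi\le(\mathbf E\chi^{1/4})^\alpha(\mathbf E\chi^{1+\delta})^{1-\alpha}$. Therefore
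$$\mathbf E_{\tau\sim(q^S)^t}\,\chi(\tau)^{1/4}\ge c^t.\tag{1}$$

**Containers of type (II).** The ratio $y(j)=d(\tau j)/d(\tau)$ has mean $1$ under $q$. Thus $q(\Gamma^{\rm II}_{\tau,L})\le1/L$, and $y\le4m$ on $V$. If some $q^S(\Gamma^{\rm II}_{\tau,L})$ is at least $K/L$, then (II) holds. Otherwise, for every $\tau$ with $d(\tau)>0$,
$$\mathbf E_{q^S}\,y^{1/4}\le1+\sum_L(2L)^{1/4}\frac KL+(4m)^{1/4}\frac{2K}h\le7K .$$
If $d(\tau)=0$, then $\chi$ vanishes on all completions of $\tau$. Multiplying over the $t$ positions and using Claim 4.6,
$$\mathbf E_{\tau\sim(q^S)^t}\,\chi(\tau)^{1/4}\le(7K\theta^{1/4})^t<c^t .$$
This contradicts (1). ∎

## 5 Finding a Small Set of Candidate Variables

### 5.1 A Walk on Positive Examples

Let $g$ be a $k$-term DNF on $N$ variables, let $g(y)=1$, and let $A$ be a set of variables. The *walk from $y$ skipping $A$* starts at $x_0=y$. Each step picks a uniformly random variable. The walk flips it if it lies outside $A$, has not been flipped before, and flipping it keeps $g=1$.

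A term is *spoiled* once the walk flips a variable on which $y$ satisfies that term. A spoiled term is never satisfied again.

**Lemma 5.1.** *Let $|P|\le N/2$ and $\rho>0$, and run the walk for $s$ steps. With probability at least $e^{-2|P|s/N}$, no variable of $P$ is picked. Conditioned on this event, the following holds except with probability $ke^{-\rho s/N}$.*

*For each term $C$ unspoiled at time $s$, there is a time $i<s$ at which fewer than $\rho$ of the variables where $y$ satisfies $C$ lie outside $A\cup P\cup\mathrm{Sens}(x_i)$.*

*Proof.* The first bound is immediate. After conditioning, the picks are independent and uniform outside $P$. While $C$ is unspoiled, picking any of the variables counted in the statement spoils it. If there are always at least $\rho$ of them, then $C$ survives with probability at most $(1-\rho/N)^s$. Take a union bound over the terms. ∎

### 5.2 Freezing Variables at Negative Examples

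**Lemma 5.2.** *Let $g$ be a $k$-term DNF and $\zeta$ a distribution on $g^{-1}(0)$. Let $W$ be a set of variables, $y$ a point, and $p,\gamma\in(0,1/2]$. Let $u$ be $y$ with each bit flipped independently with probability $p$.*

*In time polynomial in the number of variables and in $k/(p\gamma)$, one can find, with probability $1-\gamma$, a set $F\subseteq W$ of size $O(\frac kp\log\frac k{p\gamma})$ such that*
$$\Pr_{z\sim\zeta,\,u}\big[g(z\text{ with the variables of }W\setminus F\text{ overwritten by }u)=1\big]\le\gamma .$$

*Proof.* Let $\ell=\lceil Cp^{-1}\ln(k/p\gamma)\rceil$ and $J=\lceil C\gamma^{-1}\ln(k/p\gamma)\rceil$ for a large constant $C$. Start with $F=\emptyset$.

> **Algorithm 2: Freezing.** Repeat until $J$ consecutive trials add nothing to $F$.
> 1. Draw a fresh $z\sim\zeta$ and a fresh $u$.
> 2. While some variable $j\in W\setminus F$ has not been overwritten and is not sensitive at $z$, overwrite the first such $z_j$ with $u_j$.
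> 3. Add to $F$ all variables of $W\setminus F$ that were not overwritten.

The value $g(z)$ stays $0$ throughout a trial. Each overwritten literal of a term is violated with probability at least $p$, conditioned on the past. So, except with probability $k(1-p)^\ell$, every term with more than $\ell$ overwritten variables is violated on one of them. Assume that this holds in all trials.

Each variable added in step 3 is sensitive. Charge it to a term adjacent to $z$ at that variable. Different variables in a trial are charged to different terms. A charged term is violated on no overwritten variable, so after the trial it has at most $\ell$ variables in $W\setminus F$. It can be charged at most $\ell$ more times. Thus $|F|\le k(\ell+1)$.

The number of trials is therefore $\mathrm{poly}(k/p\gamma)$, and a union bound justifies our assumption. Finally, a trial that adds nothing ends at the point in the displayed event, with $g=0$ there. If the displayed probability exceeds $\gamma$, then $J$ such trials in a row occur with probability at most $e^{-\gamma J}$. A union bound over the successive values of $F$ completes the proof. ∎

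### 5.3 Reducing the Number of Variables

**Lemma 5.3.** *Let $\mu$ be an explicit distribution with $\mu_+(1)\ge1/3$, and let $\gamma=2^{-\tilde O(1)}$. In time $\mathrm{poly}(n,|\mathrm{supp}\,\mu|)2^{\tilde O(1)}$, with probability $\Omega(1/n)$, one can find a conjunction $\sigma$ and a restriction $g$ of $f$ to at most $k^3$ variables such that:*

1. *$g$ has a term $T_0$ with at most $L_0=\lceil2k\ln k\rceil+k$ literals, and $\mu_+(\sigma\wedge T_0)\ge1/(6k)$;*
2. *$\mu_-(\sigma\wedge g)\le\gamma$.*

*Proof.* Add dummy variables so that $n\ge k^2$. Draw $y$ from $\mu_+$. With probability at least $1/2$, every term satisfied by $y$ has $\mu_+$-mass at least $1/(6k)$.

Let $P$ contain one violated variable from each term that $y$ does not satisfy. Run the walk for $\lceil n/k\rceil$ steps, skipping nothing, and apply Lemma 5.1 with $\rho=2k\ln k$. With constant probability no variable of $P$ is picked and the lemma's conclusion holds. The last point then satisfies an unspoiled term $T$, which $y$ also satisfies.

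Guess the time $i$ given by the lemma for $T$. Let $\sigma$ consist of the literals of $y$ on $\mathrm{Sens}(x_i)$. Then $\sigma\subseteq T$ by Fact 2.1, and $|T\setminus\sigma|\le L_0$.

Restrict $f$ by $\sigma$. Apply Lemma 5.2 to all remaining variables, with the point $y$, rate $p=1/(10L_0)$, error $\gamma/10$, and $\zeta$ equal to $\mu_-$ conditioned on $\sigma$. (If $\mu_-(\sigma)=0$, take $F=\emptyset$.) This gives $|F|=\tilde O(k^2)$.

Draw a fresh $u$, and obtain $g$ by fixing the remaining variables outside $F$ according to $u$. The term $T$ survives with probability at least $0.9$, which gives item 1. Item 2 holds with probability at least $0.9$ by Markov's inequality. ∎

## 6 A Learner with Exponent $2/7+\delta$

Put
$$b=k^{1/7},\qquad N=k^3,\qquad t=2\lceil\log_2k\rceil,\qquad\gamma=k^{-t-8},\qquad w=2b^4+1 .$$
Assume that Lemma 5.3 has succeeded, and pad $g$ to $N$ variables. From now on, $\mu_\pm$ denote the earlier measures restricted to $\sigma$ and projected to the variables of $g$.

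Let $\mu_0$ be the restriction of $\mu_-$ to $g^{-1}(0)$. Let $\pi$ be the probability distribution obtained by conditioning $\mu_+$ on $T_0$. Then $\mu_-(g)\le\gamma$ and $\pi\le6k\mu_+$.

The algorithm keeps a list of sets of variables, called *envelopes*, each of size $\tilde O(b^8)$. Initially the list contains only $\emptyset$.

**Definition 6.1.** A term of $g$ is *covered* if some envelope contains all but $w$ of its variables. A conjunction is a *test* if some union of at most $t$ envelopes contains all but $(t+1)w$ of its variables. The list is *blind* if
$$\mu_+(Q)\le2\mu_-(Q)+6\gamma\quad\text{for every test }Q .$$

For a blind list, $\pi(Q)\le12k\mu_0(Q)+48k\gamma$. Hence every test satisfies
$$\pi(Q)\ge96k\gamma\quad\Longrightarrow\quad\mu_0(Q)\ge\frac{\pi(Q)}{24k}.\tag{2}$$

### 6.1 Normalized Influences

**Definition 6.2.** Let $\zeta$ be a distribution on $g^{-1}(0)$ and let $a$ be a literal. Write $s_a=\Pr_\zeta[a\text{ is pivotal}]$. The *normalized influence* of $a$ is
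$$\mathbf{NInf}_a[\zeta]=\frac{s_a}{s_a+\Pr_\zeta[a\text{ is satisfied}]},$$
with $0/0=0$.

The denominator is at most $1$, and it is much smaller when $a$ is rarely satisfied. Nevertheless the total stays bounded.

**Claim 6.3.** $\sum_a\mathbf{NInf}_a[\zeta]\le k$.

*Proof.* Let $e_{C,a}$ be the probability of being adjacent to the term $C$ at $a$. Then $s_a\le\sum_{C\ni a}e_{C,a}$. For $c\ge0$, the map $x\mapsto x/(x+c)$ is nondecreasing and subadditive. Also $\Pr[a\text{ is satisfied}]\ge\sum_{a'\in C\setminus\{a\}}e_{C,a'}$ for every $C\ni a$. Therefore
$$\sum_a\mathbf{NInf}_a[\zeta]\le\sum_C\sum_{a\in C}\frac{e_{C,a}}{\sum_{a'\in C}e_{C,a'}}\le k.\qquad∎$$

Take a conjunction $Z_0$ with at most $b^2\ln(1/\gamma)$ literals, and a list of at most $t$ literals. Condition $\mu_0$ on satisfying $Z_0$ and on all the listed literals being pivotal. The corresponding *influence set* consists of the variables that have a literal of normalized influence at least $1/(33b)$. It is empty if the condition has mass zero.

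There are $2^{\tilde O(b^2)}$ influence sets. Each is computable with queries, and has size at most $33kb=33b^8$ by Claim 6.3.

A *shield* is a pair $(M,a)$ in which $M$ is a covered term and $a\in M$. It is *armed* at $x$ if $x$ satisfies $M\setminus\{a\}$. Its variable is the variable of $a$.

**Lemma 6.4.** *Suppose that the list is blind. Let $\mathcal M$ be a family of at most $k$ shields, $Z$ a conjunction and $r$ a number, such that either:*

- *(i) $Z$ is empty and $r=b^6$; or*
- *(ii) $\bar a\in Z$ for every $(M,a)\in\mathcal M$, and $r=b^4$.*

*Except with probability $k^{-6}$, a point $y\sim\pi$ has the following property. If $y$ satisfies $Z$, then some union of $O(\log^2k)$ influence sets misses fewer than $r$ variables of the shields in $\mathcal M$ that are armed at $y$.*

The proof is deferred to Section 6.4.

### 6.2 Phase One: Covering Terms

> **Algorithm 3: Sampling an envelope.**
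> 1. Draw $y,y^1,\dots,y^J$ independently from $\mu_+$ (normalized), where $J=\lceil4b\ln k\rceil$.
> 2. For each $i$, apply Lemma 5.2 with error $\gamma$ and $p=1/2$. Take $\zeta$ to be $\mu_0$ normalized, and $W$ to be the set of variables where $y$ and $y^i$ differ. Let $F$ be the union of the resulting sets.
> 3. Let each of $A_0,A_1$ be a union of $O(\log^2k)$ randomly chosen influence sets.
> 4. Run the walk from $y$, skipping $A=F\cup A_0$, for $s=\lceil2N\ln k/b^4\rceil$ steps. Choose a random time $i<s$.
> 5. Output $A\cup A_1\cup\mathrm{Sens}(x_i)$.

A run is abandoned if a step is undefined or exceeds its time or size bound. Note that the algorithm does not look at the current list.

**Lemma 6.5.** *If the list is blind, then with probability $2^{-\tilde O(b^2)}$ Algorithm 3 outputs an envelope that covers a previously uncovered term.*

*Proof.* With probability at least $(6k)^{-J-1}$, all points in step 1 satisfy $T_0$. Condition on this, so that they are independent samples from $\pi$.

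A *truncation* is a term with at most one literal deleted. There are at most $2k^4$ truncations. With probability $1-o(1)$, every truncation satisfied by $y$ has $\pi$-mass at least $k^{-6}$. By (2), every truncation of a covered term that $y$ satisfies then has $\mu_0$-mass at least $k^{-7}/24$. In particular, $y$ satisfies no covered term, since $g=0$ on the support of $\mu_0$.

Let $P(y)$ be the set of variables at which $y$ is adjacent to a covered term. Then $|P(y)|\le k$.

**Freezing most of $P(y)$.** For a covered term $M$, let $e(M,a)$ be the $\pi$-probability of being adjacent to $M$ at $a$. Put $e(M)=\sum_ae(M,a)$, and let $a^*(M)$ maximize $e(M,a)$. We distinguish three ways in which $y$ can be adjacent to $M$ at a literal $a$.

*Case 1: $e(M)<1/b$.* With probability at least $0.9$, there are at most $10k/b=10b^6$ such terms.

*Case 2: $a=a^*(M)$.* Apply Lemma 6.4(i) to the shields $(M,a^*(M))$. With probability $1-o(1)$, a suitable choice of $A_0$ misses fewer than $b^6$ of these variables.

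*Case 3: $e(M)\ge1/b$ and $a\ne a^*(M)$.* Then $e(M)-e(M,a)\ge1/(2b)$. With probability $1-o(1)$, for every such $M$ some $y^i$ is adjacent to $M$ at a different literal. The points $y$ and $y^i$ then differ on exactly two variables of $M$, one of which is the variable of $a$.

Suppose that this variable is missing from the set found for $i$ in step 2. A point from $\zeta$ satisfies $M\setminus\{a\}$ with probability at least $k^{-7}/24$. After the overwriting in Lemma 5.2, it satisfies $M$ with probability at least $1/4$. Since $k^{-7}/96>\gamma$, this contradicts that lemma. So the variable lies in $F$.

Together, for a suitable $A_0$,
$$|P(y)\setminus A|\le11b^6,\qquad|A|=\tilde O(b^8).\tag{3}$$

**Shields of truncations.** For each truncation $Z$, let $\mathcal M_Z$ consist of the shields $(M,a)$ for which $a$ is the only literal of $M$ with $\bar a\in Z$. There are at most $k$ of them. If $y$ satisfies $Z$, then every variable in $P(y)\cap\mathrm{var}(Z)$ belongs to a shield in $\mathcal M_Z$ that is armed at $y$.

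By Lemma 6.4(ii) and a union bound, the following holds with probability $1-o(1)$. For every truncation $Z$ satisfied by $y$, some choice of $A_1$ has
$$|(P(y)\cap\mathrm{var}(Z))\setminus A_1|<b^4.\tag{4}$$

All events so far hold together with probability at least $1/2$. Step 3 chooses a suitable $A_0$ with probability $2^{-\tilde O(b^2)}$. Fix such an outcome.

**The walk.** By (3) and Lemma 5.1, no variable of $P(y)\setminus A$ is picked with probability $2^{-\tilde O(b^6/b^4)}=2^{-\tilde O(b^2)}$. Condition on this. Each other variable is now picked with probability between $1/N$ and $2/N$ per step.

Call a term *open* if $y$ satisfies it, or if $y$ is adjacent to it at a variable outside $A\cup P(y)$. Open terms are uncovered. The following three events hold together with probability at least $1/2$.

1. *The walk satisfies only open terms.* Variables in $A\cup P(y)$ are never flipped. A term that $y$ violates in two or more places requires two specified variables to be picked. The total probability of this is at most $k(2s/N)^2=\tilde O(b^7/b^8)=o(1)$.

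2. *Every $\mathrm{Sens}(x_i)$ has size $\tilde O(b^8)$.* Let $s_0=\lfloor N/(20L_0)\rfloor$. With probability at least $0.9$, the first $s_0$ picks avoid $\mathrm{var}(T_0)$. Until time $s_0$ the walk then satisfies $T_0$, so $|\mathrm{Sens}(x_i)|\le L_0$, and it flips every newly picked variable outside $A$. Except with probability $1/k$, this spoils every open term with more than $L_0+|A|+k+1+80L_0\ln k$ variables. Event 1 and Fact 2.1 then give the bound at later times.

3. *The conclusion of Lemma 5.1 holds with $\rho=b^4$.* This fails with probability at most $1/k$.

The point $x_s$ satisfies an open, unspoiled term $C$. Let $Z$ be the truncation of $C$ formed by its literals that $y$ satisfies. By event 3, at some time $i$ fewer than $b^4$ variables of $Z$ lie outside $A\cup P(y)\cup\mathrm{Sens}(x_i)$.

With probability $2^{-\tilde O(b^2)}$, the algorithm chooses this time and a set $A_1$ satisfying (4). Its output then misses at most $2b^4+1=w$ variables of $C$. ∎

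### 6.3 Phase Two: Finding a Weak Hypothesis

**Theorem 1.1, restated.** *For every constant $\delta>0$, $k$-term DNF formulas are PAC learnable with membership queries in time $\mathrm{poly}(n,1/\varepsilon)\cdot2^{O(k^{2/7+\delta})}$.*

*Proof.* We verify the hypothesis of Fact 2.4. If the positive examples have mass below $1/3$, the constant function has advantage at least $1/3$. Otherwise apply Lemma 5.3, and assume that it succeeds.

Run Algorithm 3 in $k+1$ blocks of $2^{\tilde O(b^2)}$ independent runs, adding every output to the list. By Lemma 6.5, a block that starts with a blind list covers a new term except with probability $1/(2k+2)$. There are at most $k$ terms. So with probability at least $1/2$, some block starts with a list that is not blind. Adding envelopes only adds tests, so the final list is not blind either. Fix a test $Q$ with
$$\mu_+(Q)>2\mu_-(Q)+6\gamma .$$

Choose $m=\tilde O(b^8)$ so that every union of $t$ envelopes has size at most $m/2$ and $(t+1)w\le\sqrt m$. Apply Theorem 4.1 to each union of at most $t$ envelopes, with $\nu$ equal to $\mu_+$ normalized. There are $2^{\tilde O(b^2)}$ unions, and
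$$D=\tilde O(m^{1/4+\delta})=\tilde O(k^{2/7+8\delta/7}).$$

With probability at least $1/2$, the circuits for the union belonging to $Q$ have a combination $F$ of weight at most $2^D$ with
$$\mu_+(F)-\mu_-(F)\ \ge\ \big(\tfrac12\mu_+(Q)-\gamma\big)-\big(\mu_-(Q)+\gamma\big)\ >\ \gamma .$$
One of these circuits $\phi$ therefore has $|\mu_+(\phi)-\mu_-(\phi)|\ge\gamma2^{-D}$. We find it by evaluating all the circuits on the sample.

The circuit $\sigma\wedge\phi$ has the same advantage for the original distribution. Its size is $\mathrm{poly}(n)2^{O(D)}$, independent of the sample size. The whole procedure succeeds with probability $\Omega(1/n)$. Apply Fact 2.4, and replace $\delta$ by $\delta/2$. ∎

### 6.4 Proof of Lemma 6.4

Call an ordered $t$-tuple of shields from $\mathcal M$ *rare* if
$$\pi(Z\text{ holds and all }t\text{ shields are armed})<\tfrac14k^{-6}(r/k)^t .$$
There are at most $k^t$ tuples. By Markov's inequality, except with probability $k^{-6}$, the point $y$ either violates $Z$ or arms at most $r^t/4$ rare tuples. Fix a point $y$ that satisfies $Z$ and this bound.

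Let $\lambda=\log_2k$. Let $\mathcal B\subseteq\mathcal M$ be any set of at least $r$ shields that are armed at $y$ and have distinct variables. It suffices to find an influence set containing the variables of a $1/(4\lambda)$ fraction of $\mathcal B$. Repeating this $O(\log^2k)$ times then proves the lemma.

Draw $(M_1,a_1),\dots,(M_t,a_t)$ independently and uniformly from $\mathcal B$. The tuple is not rare with probability at least $3/4$. Along the way, maintain a class of points, initially $g^{-1}(0)$, and a conjunction $Z_0\subseteq Z$, initially empty. For $i=1,\dots,t$:

1. While some literal of $Z$ is violated by more than a $b^{-2}$ fraction of the $\mu_0$-mass of the class, add it to $Z_0$ and restrict the class to points satisfying it.
2. Reveal $(M_i,a_i)$, and restrict the class to points where $a_i$ is pivotal.

Stop if the mass of the class falls below
$$\mu_*=\frac{k^{-7}}{96}\Big(\frac rk\Big)^t\ \ge\gamma .$$
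Each addition in step 1 multiplies the mass by at most $1-b^{-2}$. So $|Z_0|\le b^2\ln(1/\gamma)$ as long as the process has not stopped.

**A tuple that is not rare never causes a stop.** At any moment, including just after an addition, $|Z_0|\le w$. Hence
$$Q=Z_0\wedge\bigwedge_{i=1}^t(M_i\setminus\{a_i\})$$
is a test. Its $\pi$-mass is at least $\frac14k^{-6}(r/k)^t\ge96k\gamma$, so (2) gives $\mu_0(Q)\ge\mu_*$. Every zero of $g$ that satisfies $Q$ has all the $a_i$ pivotal, and so lies in the class.

**Many shields are frequent in some class.** In a class reached at the end of step 1, call $(M,a)\in\mathcal B$ *frequent* if $s_a\ge r/(32k)$ under $\mu_0$ conditioned on that class.

Suppose that in every such class less than a $1/(4\lambda)$ fraction of $\mathcal B$ is frequent. Then with probability at least $1/2$, at most $t/(2\lambda)$ of the revealed shields are frequent. Some tuple has this property and is not rare. Its final class has mass at most
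$$\Big(\frac r{32k}\Big)^{t-t/(2\lambda)}\le\Big(\frac rk\Big)^t32^{-t}\,2^{t/2}\le\Big(\frac rk\Big)^tk^{-8}<\mu_* ,$$
a contradiction. So in some class, at least a $1/(4\lambda)$ fraction of $\mathcal B$ is frequent.

**Frequent shields have large normalized influence.** In case (i), $\mathbf{NInf}_a\ge s_a\ge1/(32b)$. In case (ii), $\bar a\in Z$, so step 1 ensures that $a$ is satisfied with probability at most $b^{-2}$. Since $s_a\ge b^{-3}/32$,
$$\mathbf{NInf}_a\ge\frac{b^{-3}/32}{b^{-3}/32+b^{-2}}\ge\frac1{33b}.$$
In both cases, the influence set of this class contains the variables of all frequent shields. ∎

## 7 Conclusions and Open Problems

The exponent $2/7$ comes from combining envelopes of size $\tilde O(k^{8/7})$ with Theorem 4.1. It is natural to ask whether envelopes of size $\tilde O(k)$ can be found within a smaller budget, giving the exponent $1/4+\delta$.

The features of Section 4 depend on the distribution, and we do not know how to bound the number of times they must be rebuilt against adversarial counterexamples. Whether Theorem 1.1 holds with equivalence queries is therefore open.

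Finally, the optimal dependence on $k$ is unknown. In particular, our methods do not decide whether time $\mathrm{poly}(n)2^{k^{o(1)}}$ is possible.

## References

[AK95] D. Angluin and M. Kharitonov. When won't membership queries help? *JCSS*, 1995.

[AL86] R. Aharoni and N. Linial. Minimal non-two-colorable hypergraphs and minimal unsatisfiable formulas. *JCTA*, 1986.

[Amb10] A. Ambainis. Quantum search with variable times. *Theory of Computing Systems*, 2010.

[ANPS25] J. Alman, S. Nadimpalli, S. Patel and R. Servedio. Faster exact learning of $k$-term DNFs with membership and equivalence queries. *FOCS*, 2025. arXiv:2507.20336.

[BBB+00] A. Beimel, F. Bergadano, N. Bshouty, E. Kushilevitz and S. Varricchio. Learning functions represented as multiplicity automata. *JACM*, 2000.

[BEHW87] A. Blumer, A. Ehrenfeucht, D. Haussler and M. Warmuth. Occam's razor. *IPL*, 1987.

[BFS86] L. Babai, P. Frankl and J. Simon. Complexity classes in communication complexity theory. *FOCS*, 1986.

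[BGK15] R. Bottesch, D. Gavinsky and H. Klauck. Correlation in hard distributions in communication complexity. *RANDOM*, 2015.

[BMS15] J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs. *JAMS*, 2015.

[BR95] A. Blum and S. Rudich. Fast learning of $k$-term DNF formulas with queries. *JCSS*, 1995.

[BRS11] B. Barak, P. Raghavendra and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. *FOCS*, 2011.

[Bsh95] N. Bshouty. Exact learning Boolean functions via the monotone theory. *Information and Computation*, 1995.

[CPS26] X. Chen, S. Patel and R. Servedio. A mysterious connection between tolerant junta testing and agnostically learning conjunctions. 2026. arXiv:2504.16065.

[DKR25] I. Diakonikolas, D. Kane and L. Ren. Faster algorithms for agnostically learning disjunctions and their implications. 2025.

[Fre95] Y. Freund. Boosting a weak learning algorithm by majority. *Information and Computation*, 1995.

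[ITW21] V. Iyer, A. Tal and M. Whitmeyer. Junta distance approximation with sub-exponential queries. *CCC*, 2021.

[KM23] Z. Kelley and R. Meka. Strong bounds for 3-progressions. *FOCS*, 2023.

[KS04] A. Klivans and R. Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$. *JCSS*, 2004.

[Kus97] E. Kushilevitz. A simple algorithm for learning $O(\log n)$-term DNF. *IPL*, 1997.

[Pat92] R. Paturi. On the degree of polynomials that approximate symmetric Boolean functions. *STOC*, 1992.

[Tal94] M. Talagrand. On Russo's approximate zero-one law. *Annals of Probability*, 1994.

[Val84] L. Valiant. A theory of the learnable. *CACM*, 1984.
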